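\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\RP}{\mathbb RP}
\newcommand{\XX}{\mathscr X}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\w}{\widetilde}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\In}{In}

\begin{document}
\title{The Dimension of Coxeter Boundaries\\ of Rational Dimension One}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we prove that if the rational homology of a real moment-angle complex
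vanishes above degree $2$, then so does its integral homology. As an application, we show
that a finitely generated Coxeter group of rational virtual cohomological dimension at
most $2$ has virtual cohomological dimension at most $3$. So a Coxeter boundary of
rational dimension $1$ has covering dimension at most $2$. The bound is sharp, and it
answers a question of Dranishnikov in the negative for every $n\geqslant3$.
\end{abstract}

\begin{center}{\bf Table of Contents}\end{center}

Section 1\, Introduction

Section 2\, Total Homology

Section 3\, Determinant of a Pair

Section 4\, Three Subcomplexes

Section 5\, Integral Total Homology

Section 6\, Coxeter Groups and Boundaries

\section{Introduction}

The cohomological dimension of a compact metric space depends on the coefficients.
Pontryagin's surfaces have covering dimension $2$ and rational dimension $1$, and
classical dimension theory provides, for every $n$, a compactum of covering dimension $n$
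and rational dimension $1$ (see \cite{Ku}). Dranishnikov \cite{Dr4} showed that the
dimension of such an example can be arbitrarily large even among Markov compacta, which
are built from finitely many pieces by a recursive rule. Boundaries of Coxeter groups
have a similar recursive nature, so it is natural to look for such examples among them.

A finitely generated Coxeter group $W$ acts on its Davis complex, whose visual boundary
is denoted by $\partial W$. For $W$ infinite and $R=\Z,\Q$ or $\F_p$, the formula of
Bestvina and Mess \cite{BM},\cite{Be2},\cite{Dr3} reads
$$\dim_R\partial W=\vcd_RW-1,$$
where $\vcd_R$ is the virtual cohomological dimension over $R$. Bestvina \cite{Be1},
Davis \cite{Da} and Dranishnikov \cite{Dr1} expressed $\vcd_RW$ through the nerve of $W$.
Groups of rational dimension $2$ and integral dimension $3$ were found by Bestvina and
Mess \cite{BM}, and Dranishnikov \cite{Dr1},\cite{Dr2} realized Pontryagin surfaces as
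boundaries of Coxeter groups. Further results on the dependence on $R$ are due to Dicks
and Leary \cite{DL} and Hosaka and Yokoi \cite{HY}. The following question of
Dranishnikov is recorded in Kapovich's problem list \cite{Ka}.
\begin{quote}
Given $n$, is there a Coxeter group whose boundary has dimension $n$ and rational
dimension $1$?
\end{quote}
The examples above answer it for $n=2$. As far as we know, no example with
$n\geqslant3$ and no upper bound for $n$ has appeared.

In this paper, we settle the question. We prove in Theorem 6.2 and Theorem 6.3 that
$$\vcd_\Q W\leqslant2\ \Longrightarrow\ \vcd_\Z W\leqslant3,\qquad
\dim_\Q\partial W\leqslant1\ \Longrightarrow\ \dim\partial W\leqslant2$$
for every finitely generated Coxeter group, right-angled or not. In Theorem 6.4 we list
all functions $p\mapsto\vcd_{\F_p}W$ that occur when $\vcd_\Q W=2$.

Our notation comes from Zheng's computation \cite{Z} of the homology of polyhedral
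products. There the contribution of a simplicial complex $K$ is its total homology
$$\bigoplus_{\sigma\cap\omega=\emptyset}\w H_{*-1}(K_{\sigma,\omega}),\qquad
K_{\sigma,\omega}=({\rm link}_K\sigma)|_\omega.$$
Our main result, Theorem 5.1, says that if the total homology of $K$ vanishes above
degree $2$ over $\Q$, then it does so over $\Z$. In other words, a finite complex none of
whose full subcomplexes has rational homology in degrees $\geqslant2$ has no integral
homology in these degrees. The family $K_{\sigma,\omega}$ is closed under taking links
and deleting vertices, and this reduces the theorem to a question on the kernel of
$H_1(A)\to H_1(X)$ for a single pair $(X,A)$.

One theme of \cite{Z} is that a pair carries more information than its homology
homomorphism, because the diagonal map ties the kernel to the other homology classes. A
similar phenomenon appears here as an obstruction. Theorem 4.2 shows that a certain kind of kernel does
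not occur at all, although there is no additive reason against it. In the simplest case
the obstruction is a cup product (Example 4.3). In general we detect it by a determinant
in the group ring of an abelian cover. Testing such a determinant against characters is
a familiar device in the theory of Alexander polynomials and Reidemeister torsion
(see \cite{Tu}).

Theorem 5.1 also has a consequence for monomial ideals, whose Betti numbers are known to
depend on the characteristic (see \cite{DK}, and \cite{CKV} for the relation with Coxeter
groups). By Theorem 5.3, regularity at most $2$ in characteristic $0$ forces regularity
at most $3$ in every characteristic.

\section{Total Homology}

{\bf Notations and Conventions}\, $K$ is a simplicial complex on $[m]=\{1,\dots,m\}$.
Ghost vertices are allowed. The complex $\{\emptyset\}$ has reduced homology in degree
$-1$, and the void complex has none. The coefficient ring $R$ is $\Z$ or a field, and it
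is $\Z$ when omitted. We write $\sigma\cup v$ for $\sigma\cup\{v\}$, and $\XX_m$ for the
set of pairs $(\sigma,\omega)$ of disjoint subsets of $[m]$.

\begin{Definition}[\cite{Z}]
For $(\sigma,\omega)\in\XX_m$, let
$$K_{\sigma,\omega}=\{\tau\subset\omega\mid\sigma\cup\tau\in K\},\qquad
H_j^{\sigma,\omega}(K;R)=\w H_{j-1}(K_{\sigma,\omega};R).$$
So $K_{\sigma,\omega}$ is a complex on $\omega$, void if $\sigma\notin K$. The
{\it total homology} of $K$ is the direct sum of all $H_*^{\sigma,\omega}(K;R)$.

For CW-pairs $(X_k,A_k)$, $k\in[m]$, the {\it polyhedral product}
$\ZZ(K;\underline X,\underline A)$ consists of the points $x\in X_1\times\cdots\times X_m$
with $\{k\mid x_k\notin A_k\}\in K$.
\end{Definition}

\begin{Theorem}[{\cite[Theorem 4.8]{Z}}]
Let $(X_k,A_k)$ be based CW-pairs and $i_k\colon H_*(A_k;R)\to H_*(X_k;R)$ be induced by
inclusion. Suppose that the kernel, image and cokernel of each $i_k$ are free. Then
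$$H_*(\ZZ(K;\underline X,\underline A);R)\cong\bigoplus_{(\sigma,\omega)\in\XX_m}
H_*^{\sigma,\omega}(K;R)\otimes E_1\otimes\cdots\otimes E_m,$$
where $E_k$ is $\coker i_k$ for $k\in\sigma$, $\ker i_k$ for $k\in\omega$, and $\im i_k$
for the other $k$.
\end{Theorem}

For the real moment-angle complex this is the well-known formula (see \cite{BBCG})
\begin{equation}\label{real}
H_j(\ZZ(K;D^1,S^0);R)\cong\bigoplus_{\omega\subset[m]}\w H_{j-1}(K_{\emptyset,\omega};R).
\end{equation}

\begin{Definition}
Let $d\geqslant0$. We say that $K$ is {\it $d$-Leray over $R$} if
$\w H_j(K_{\sigma,\omega};R)=0$ for all $j\geqslant d$ and all $(\sigma,\omega)\in\XX_m$,
i.e., if its total homology vanishes above degree $d$.
\end{Definition}

Since $(K_{\sigma,\omega})_{\sigma',\omega'}=K_{\sigma\cup\sigma',\omega'}$, every
$K_{\sigma,\omega}$ is $d$-Leray over $R$ if $K$ is. The next theorem is essentially known
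(compare \cite{KM},\cite{Dr1}). We prove it in the form that we need.

\begin{Theorem}
The following conditions are equivalent.

(1) $K$ is $d$-Leray over $R$.

(2) $H_j(\ZZ(K;D^1,S^0);R)=0$ for all $j>d$.

(3) $\w H_j(K_{\emptyset,[m]\setminus\tau};R)=0$ for all $j\geqslant d$ and all $\tau\in K$.
\end{Theorem}

\begin{proof}
Formula (\ref{real}) gives (1)$\Rightarrow$(2)$\Rightarrow$(3). Assume (3), and call a
complex small if its reduced homology over $R$ vanishes in degrees $\geqslant d$.

For $v\notin\sigma\cup\omega$, the faces of $K_{\sigma,\omega\cup v}$ that contain $v$
correspond to the faces of $K_{\sigma\cup v,\omega}$. So there is an exact sequence
$$\w H_{j+1}(K_{\sigma,\omega\cup v};R)\to\w H_j(K_{\sigma\cup v,\omega};R)\to
\w H_j(K_{\sigma,\omega};R)\to\w H_j(K_{\sigma,\omega\cup v};R).$$
It has two consequences.

(a) If $K_{\sigma,\omega\cup v}$ and $K_{\sigma,\omega}$ are small, so is
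$K_{\sigma\cup v,\omega}$.

(b) If $K_{\sigma,\omega\cup v}$ and $K_{\sigma\cup v,\omega}$ are small, so is
$K_{\sigma,\omega}$.

We claim that $K_{\sigma,\omega}$ is small whenever $[m]\setminus\omega\in K$. For
$\sigma=\emptyset$ this is (3), and the general case follows from (a) by induction on
$|\sigma|$. In particular $K_{\sigma,[m]\setminus\sigma}$ is small for $\sigma\in K$, and
it is void for $\sigma\notin K$. Now (b) and induction on $m-|\sigma|-|\omega|$ show that
every $K_{\sigma,\omega}$ is small.
\end{proof}

\section{Determinant of a Pair}

{\bf Notations and Conventions}\, All CW-complexes in Sections 3 and 4 are finite. Fix a
prime $p$ and a finite abelian $p$-group $G$, written multiplicatively. The group ring
$\Lambda=\Z_{(p)}[G]$ is a commutative local ring with residue field $\F_p$. A character
$\chi\colon G\to\C^\times$ extends to a ring homomorphism $\chi\colon\Lambda\to\C$, and an
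element of $\Lambda$ is determined by its values under all characters.

\begin{Definition}
Let $X$ be a connected CW-complex and $\varphi\colon H_1(X)\to G$ an epimorphism. Let
$\w X$ be the associated $G$-cover. For subcomplexes $Y'\subset Y\subset X$, let
$C_*(Y,Y';\Lambda)$ be the relative cellular chain complex, with coefficients in
$\Z_{(p)}$, of their preimages in $\w X$. It is a bounded complex of finitely generated
free $\Lambda$-modules. For a character $\chi$, put
$$H_*(Y,Y';\chi)=H_*\big(C_*(Y,Y';\Lambda)\otimes_\chi\C\big).$$
We say that $\chi$ is {\it trivial on $Y$} if it is trivial on the image of $H_1(Y)$
in $G$.
\end{Definition}

This is homology with local coefficients of rank one, and it has the usual exact
sequences. The alternating sum of the dimensions of $H_*(Y;\chi)$ is the Euler
characteristic of $Y$. For connected $Y$, we have $H_*(Y;\chi)\cong H_*(Y;\C)$ if $\chi$
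is trivial on $Y$, and $H_0(Y;\chi)=0$ otherwise.

\begin{Lemma}
$C_*(Y,Y';\Lambda)$ is chain homotopy equivalent to a complex of free $\Lambda$-modules
whose rank in degree $j$ is $\dim H_j(Y,Y';\F_p)$. In particular,
$H_j(Y,Y';\F_p)=0$ implies $H_j(Y,Y';\chi)=0$ for every $\chi$.
\end{Lemma}

\begin{proof}
If the matrix of some differential has a unit entry, a change of bases splits off a
contractible summand $\Lambda\stackrel{\cong}{\to}\Lambda$. After finitely many such steps
all entries lie in the maximal ideal. The remaining complex has zero differential after
tensoring with $\F_p$. Since $C_*(Y,Y';\Lambda)\otimes_\Lambda\F_p=C_*(Y,Y';\F_p)$, its
ranks are as stated.
\end{proof}

\begin{Definition}
A CW-complex $Y$ is a {\it homology Moore complex} if it is connected, $H_1(Y)$ is finite
and $H_j(Y)=0$ for all $j\geqslant2$.
\end{Definition}

\begin{Lemma}
Let $Y\subset X$ be a homology Moore complex. Then $H_2(Y;\chi)=0$ if and only if $\chi$
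is trivial on $Y$.
\end{Lemma}

\begin{proof}
If $\chi$ is trivial on $Y$, then $H_2(Y;\chi)\cong H_2(Y;\C)=0$. Otherwise
$H_0(Y;\chi)=0$. For $j\geqslant3$ we have $H_j(Y;\F_p)=0$, so $H_j(Y;\chi)=0$ by
Lemma 3.2. The Euler characteristic of $Y$ is $1$. Hence
$\dim H_2(Y;\chi)=1+\dim H_1(Y;\chi)>0$.
\end{proof}

\begin{Definition}
Let $U\subset X$ be homology Moore complexes such that $H_1(U)\to H_1(X)$ is injective.
Then $H_j(X,U)=0$ for $j\neq1$, and $H_1(X,U)$ is the finite group $H_1(X)/H_1(U)$. So
$H_*(X,U;\F_p)$ is concentrated in degrees $1$ and $2$, where it has the same dimension
$r$. By Lemma 3.2, $C_*(X,U;\Lambda)$ is chain homotopy equivalent to a complex
$$\Lambda^r\stackrel{D}{\longrightarrow}\Lambda^r$$
in degrees $2$ and $1$. Fix one such complex. The {\it determinant} of $(X,U)$ is
$\Delta=\det D\in\Lambda$, with $\Delta=1$ if $r=0$.
\end{Definition}

\begin{Theorem}
Let $(X,U)$ be as in Definition 3.5 and $T=G/\varphi(H_1(U))$.

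(1) For every character $\chi$ of $G$,
$$\chi(\Delta)=0\iff H_2(X,U;\chi)\neq0\iff H_1(X,U;\chi)\neq0.$$

(2) Suppose that $\varphi$ induces an isomorphism $H_1(X,U)\otimes\Z_{(p)}\cong T$. Then
the image of $\Delta$ in $\Z_{(p)}[T]$ is $u\sum_{t\in T}t$ for a unit $u$ of $\Z_{(p)}$.
In particular, this image is not divisible by $p$.
\end{Theorem}

\begin{proof}
The two groups in (1) are the kernel and the cokernel of the square matrix $\chi(D)$.
This proves (1).

Let $\chi$ be a nontrivial character of $T$, regarded as a character of $G$. It is
trivial on $U$ and nontrivial on $X$. So $H_0(U;\chi)=\C$ and $H_0(X;\chi)=0$. Hence
$H_1(X,U;\chi)\neq0$, and $\chi(\Delta)=0$ by (1).

The trivial character is the augmentation $\varepsilon\colon\Lambda\to\Z_{(p)}$. The
cokernel of $\varepsilon(D)$ is $H_1(X,U;\Z_{(p)})\cong T$. So
$\varepsilon(\Delta)=u|T|$ for a unit $u$. Thus the image of $\Delta$ and the element
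$u\sum_{t\in T}t$ have the same value under every character of $T$, and they are equal.
\end{proof}

\section{Three Subcomplexes}

Three subgroups of an abelian group can be independent in pairs without being
independent. We show that this cannot happen to the first homology groups of homology
Moore complexes.

\begin{Theorem}
Let $X$ be a homology Moore complex, and let $A,B,C$ be pairwise disjoint subcomplexes
that are homology Moore complexes. Suppose that the direct sum of any two of
$H_1(A),H_1(B),H_1(C)$ maps injectively to $H_1(X)$. Then
$$H_1(A)\oplus H_1(B)\oplus H_1(C)\to H_1(X)$$
is injective.
\end{Theorem}

\begin{proof}
Put $M=H_1(X)$, and identify $H_1(A),H_1(B),H_1(C)$ with subgroups $M_A,M_B,M_C$ of $M$.
Suppose that the kernel is not zero, and take an element $(a,b,c)$ of prime order $p$ in
it. By the hypothesis on pairs, none of $a,b,c$ is zero. So each has order $p$, and
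$a+b+c=0$ in $M$.

Let $G=(M/M_B)\otimes\Z_{(p)}$, written multiplicatively, and let
$\varphi\colon M\to G$ be the projection. Put $g=\varphi(a)$. Since $M_A\cap M_B=0$, the
element $g$ has order $p$. Moreover $\varphi(c)=g^{-1}$.

Let $U$ be the union of $A$, $B$ and a shortest edge path in $X$ from $A$ to $B$. The path
is an arc that meets $A\cup B$ only in its end points. So $U$ is a homology Moore complex
with $H_1(U)=M_A\oplus M_B\subset M$. Let $\Delta$ be the determinant of $(X,U)$. The
group $T=G/\varphi(H_1(U))$ is $(M/(M_A+M_B))\otimes\Z_{(p)}$, so Theorem 3.6(2) applies.

We claim that
\begin{equation}\label{claim}
\chi(\Delta)=0\quad\text{for every character $\chi$ of $G$ with $\chi(g)\neq1$.}
\end{equation}
Such a character is trivial on $B$, by the choice of $G$. It is nontrivial on $C$,
because $\varphi(c)=g^{-1}$. By Lemma 3.4,
$$H_2(B;\chi)=0,\qquad H_2(C;\chi)\neq0.$$
The cells of $U$ outside $A\sqcup B$ have dimension at most $1$. Therefore
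$$H_2(U;\chi)=H_2(A;\chi)\oplus H_2(B;\chi)=H_2(A;\chi).$$
On the other hand, the integral exact sequence of $(X,A\sqcup C)$ gives
$$H_3(X,A\sqcup C)=0,\qquad H_2(X,A\sqcup C)=\ker(M_A\oplus M_C\to M)=0.$$
So $H_3(X,A\sqcup C;\F_p)=0$, and $H_3(X,A\sqcup C;\chi)=0$ by Lemma 3.2. Hence
$$H_2(A;\chi)\oplus H_2(C;\chi)\to H_2(X;\chi)$$
is injective. It follows that $H_2(U;\chi)\to H_2(X;\chi)$ is not onto. So
$H_2(X,U;\chi)\neq0$, and Theorem 3.6(1) gives (\ref{claim}).

By (\ref{claim}), every character of $G$ vanishes on $(g-1)\Delta$. So $g\Delta=\Delta$,
i.e., the coefficients of $\Delta$ are constant on the cosets of $\langle g\rangle$. Each
coset has $p$ elements. Since $g\in\varphi(H_1(U))$, each fibre of $G\to T$ is a union of
such cosets. Thus every coefficient of the image of $\Delta$ in $\Z_{(p)}[T]$ is
divisible by $p$. This contradicts Theorem 3.6(2).
\end{proof}

\begin{Theorem}
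Let $A_1,A_2,A_3$ be pairwise disjoint subcomplexes of a CW-complex $X$. Suppose that
$H_j(X)=0$ and $H_j(A_i)=0$ for all $j\geqslant2$ and all $i$. Put
$$N=\ker\big(H_1(A_1)\oplus H_1(A_2)\oplus H_1(A_3)\to H_1(X)\big).$$
If $N$ is finite and each of the three projections $N\to H_1(A_i)$ is injective, then
$N=0$.
\end{Theorem}

\begin{proof}
We may assume that no $A_i$ is empty. We attach cells in three steps, keeping the
hypotheses and the group $N$. A cell attached to $A_i$ is also a new cell of $X$, so the
$A_i$ stay disjoint.

(1) Make each $A_i$ connected by attaching $1$-cells that join its components in the
pattern of a tree. Then attach further $1$-cells to make $X$ connected. This changes no
homology group of degree $\geqslant2$ and none of the groups $H_1(A_i)$. The old $H_1(X)$
embeds in the new one. So $N$ is unchanged.

(2) Write $H_1(A_i)=T_i\oplus F_i$ with $T_i$ finite and $F_i$ free. Since $N$ is finite,
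it lies in $T_1\oplus T_2\oplus T_3$. So $F=F_1\oplus F_2\oplus F_3$ maps injectively to
$H_1(X)$. Attach $2$-cells to each $A_i$ along loops that represent a basis of $F_i$.
The attaching classes are linearly independent in $H_1(A_i)$ and, all together, in
$H_1(X)$. So no homology of degree $\geqslant2$ is created. The new first homology groups
are $T_i$ and $H_1(X)/F$. An element $t\in T_1\oplus T_2\oplus T_3$ lies in the new kernel
if and only if $t-f\in N$ for some $f\in F$, and this forces $f=0$. So $N$ is unchanged.

(3) Attach $2$-cells to $X$ along loops that represent a basis of a free complement to
the torsion subgroup of $H_1(X)$. Again no homology of degree $\geqslant2$ is created. The
torsion subgroup contains the images of all $T_i$ and maps isomorphically onto the new
$H_1(X)$. So $N$ is unchanged.

Now $X$ and the $A_i$ are homology Moore complexes. An element of $N$ with one zero
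coordinate is zero. So the direct sum of any two of the $H_1(A_i)$ maps injectively to
$H_1(X)$, and $N=0$ by Theorem 4.1.
\end{proof}

\begin{Example}
If $H_1(X)$ has exponent $2$, Theorem 4.1 can be read off from the diagonal map. In this
case $Sq^1\colon H^1(X;\F_2)\to H^2(X;\F_2)$ is an isomorphism, and the same holds for
$A,B,C$. Define $x\cdot y=(Sq^1)^{-1}(x\cup y)$ on $H^1(X;\F_2)$. Then $x\cdot x=x$ for
all $x$, and the kernels of the restrictions to $A,B,C$ are ideals. For any ideals
$I,J,J'$ and any $x=y+y'\in I$ with $y\in J$, $y'\in J'$, we have
$$x=x\cdot y+x\cdot y'\in(I\cap J)+(I\cap J').$$
So the ideals form a distributive lattice. Passing to annihilators, we get
$M_C\cap(M_A+M_B)=(M_C\cap M_A)+(M_C\cap M_B)=0$. For odd $p$ the square of a class of
degree $1$ is zero, and the determinant takes the place of the cup product.
\end{Example}

\begin{Example}
Two subcomplexes are not enough in Theorem 4.2. For the two ends of $\RP^2\times[0,1]$,
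the kernel is $\Z/2$ and projects injectively to both summands.

The analogue of Theorem 4.1 in degree $2$ is also false. Let $P$ be the suspension of
$\RP^2$, and let $X$ be the mapping cylinder of the map $P\sqcup P\sqcup P\to P\vee P$
given by the two inclusions and the pinch map. The three copies of $H_2(P)=\Z/2$ map onto
the three subgroups of order $2$ in $H_2(X)=\Z/2\oplus\Z/2$.
\end{Example}

\section{Integral Total Homology}

\begin{Theorem}
If $K$ is $2$-Leray over $\Q$, then $K$ is $2$-Leray over $\Z$.
\end{Theorem}

\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. If
$(\sigma,\omega)\neq(\emptyset,[m])$, then $|\omega|<m$, and $K_{\sigma,\omega}$ is void
or is a complex on $\omega$ that is $2$-Leray over $\Q$. So
\begin{equation}\label{ind}
H_j(K_{\sigma,\omega})=0\quad\text{for $j\geqslant2$ and }
(\sigma,\omega)\neq(\emptyset,[m]).
\end{equation}
It remains to prove that $H_j(K)=0$ for $j\geqslant2$. This is clear if $K$ has fewer than
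three vertices. Otherwise choose distinct vertices $v_1,v_2,v_3$ of $K$. Let $t_i$ be the
barycentric coordinate of $v_i$ on $|K|$, and put
$$D_i=\{t_i\geqslant\tfrac23\},\quad A_i=\{t_i=\tfrac23\},\quad
X_i=\{t_i\leqslant\tfrac23\},\quad X=X_1\cap X_2\cap X_3.$$
Cutting the simplices of $K$ along the $A_i$ gives a finite cell structure in which all
these sets are subcomplexes. The $D_i$ are pairwise disjoint, even if the $v_i$ are
adjacent, and $D_i$ is the cone on $A_i$ with apex $v_i$. The space $A_i$ is homeomorphic
to $|K_{\{v_i\},[m]\setminus v_i}|$, and $X_i$ deformation retracts onto
$|K_{\emptyset,[m]\setminus v_i}|$. By (\ref{ind}),
$$H_j(A_i)=0,\qquad H_j(X_i)=0\qquad(j\geqslant2).$$
By excision, for $j\geqslant2$,
$$H_j(|K|,X_i)\cong H_{j-1}(A_i),\qquad
H_j(|K|,X)\cong\bigoplus_{i=1}^3H_{j-1}(A_i),$$
and the map $H_j(|K|,X)\to H_j(|K|,X_i)$ is the projection to the $i$-th summand.

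The exact sequence of $(|K|,X_i)$ shows that $H_j(K)\to H_{j-1}(A_i)$ is injective for
$j\geqslant2$ and each $i$. In particular $H_j(K)=0$ for $j\geqslant3$. For
$j\geqslant2$, consider the exact sequence
$$0=H_{j+1}(|K|,X)\to H_j(X)\to H_j(K)\to H_j(|K|,X).$$
The last map is injective, so $H_j(X)=0$ for all $j\geqslant2$. For $j=2$ the sequence
continues as
$$0\to H_2(K)\to H_1(A_1)\oplus H_1(A_2)\oplus H_1(A_3)\to H_1(X).$$
Thus $H_2(K)$ is the group $N$ of Theorem 4.2. We have seen that it projects injectively
to each summand. It is finite, because $H_2(K;\Q)=0$. By Theorem 4.2, $H_2(K)=0$.
\end{proof}

\begin{Theorem}
Suppose that $H_j(\ZZ(K;D^1,S^0);\Q)=0$ for all $j\geqslant3$.

(1) $H_j(\ZZ(K;D^1,S^0);\Z)=0$ for all $j\geqslant3$.

(2) $K$ is $3$-Leray over every field.

Dually, $H^j(K_{\sigma,\omega})=0$ for all $j\geqslant3$, and $H^2(K_{\sigma,\omega})$ is
isomorphic to the torsion subgroup of $H_1(K_{\sigma,\omega})$.
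\end{Theorem}

\begin{proof}
By Theorem 2.4 and Theorem 5.1, $K$ is $2$-Leray over $\Z$. Theorem 2.4 gives (1), and
the universal coefficient theorem gives the rest.
\end{proof}

For a proper nonzero monomial ideal $I$ and a field $k$, let $\reg_k$ and $\pd_k$ denote
the regularity and the projective dimension of $k[x_1,\dots,x_m]/I$.

\begin{Theorem}
Let $I$ be a proper nonzero monomial ideal and $k$ any field. If $\reg_\Q\leqslant2$, then
$\reg_k\leqslant3$. Dually, if $\pd_\Q\leqslant3$, then $\pd_k\leqslant4$.
\end{Theorem}

\begin{proof}
Polarization preserves graded Betti numbers over every field, so we may assume that $I$
is the Stanley--Reisner ideal of a complex $K$. By Hochster's formula, $\reg_k$ is the
least $d$ such that $K$ is $d$-Leray over $k$ (see \cite{KM}). By Terai's theorem,
$\pd_k-1$ is the least $d$ such that the Alexander dual of $K$ is $d$-Leray over $k$
(see \cite[Chapter 5]{MS}). Apply Theorem 5.1 to $K$ and to its dual, and use the
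universal coefficient theorem.
\end{proof}

\begin{Example}
Reisner's ideal, given by the six-vertex triangulation of $\RP^2$, has $\reg_\Q=2$,
$\reg_{\F_2}=3$, $\pd_\Q=3$ and $\pd_{\F_2}=4$. So both bounds in Theorem 5.3 are sharp.
\end{Example}

\section{Coxeter Groups and Boundaries}

{\bf Notations and Conventions}\, $(W,S)$ is a Coxeter system with $S$ finite. Its nerve
$L$ is the simplicial complex on $S$ whose faces are the subsets that generate finite
subgroups. $\Gamma$ is a torsion-free subgroup of finite index in $W$, and $\vcd_RW$ is
the cohomological dimension of $\Gamma$ over $R$. Since $\Gamma$ has a finite classifying
space, this is the largest $n$ with $H^n(\Gamma;R\Gamma)\neq0$. In this section $R$ is
$\Z$, $\Q$ or $\F_p$.

For $w\in W$, let $\In(w)$ be the set of $s\in S$ such that $ws$ is shorter than $w$. The
sets $\In(w)$ are exactly the faces of $L$. We use the following two known results.

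\begin{Theorem}
(1) {\rm(Davis \cite{Da})} There is an isomorphism of abelian groups
$$H^n(\Gamma;R\Gamma)\cong\bigoplus_{w\in W}
\w H^{n-1}(L_{\emptyset,S\setminus\In(w)};R).$$

(2) {\rm(Bestvina--Mess \cite{BM}, Bestvina \cite{Be2}, Dranishnikov
\cite{Dr1},\cite{Dr3})} If $W$ is infinite, then $\dim_R\partial W=\vcd_RW-1$, and the
covering dimension of $\partial W$ equals $\dim_\Z\partial W$.
\end{Theorem}

Formula (1) is usually stated over $\Z$. The other cases follow by applying the universal
coefficient theorem to both sides. By (1) and Theorem 2.4, for $R$ a field, $\vcd_RW$ is
the least $d$ such that $L$ is $d$-Leray over $R$.

\begin{Theorem}
If $\vcd_\Q W\leqslant2$, then $\vcd_\Z W\leqslant3$. Moreover, $H^3(\Gamma;\Z\Gamma)$ is
a direct sum of finite groups of bounded order.
\end{Theorem}

\begin{proof}
The nerve $L$ is $2$-Leray over $\Q$, hence over $\Z$ by Theorem 5.1. So for every
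$\omega\subset S$ we have $H^j(L_{\emptyset,\omega})=0$ for $j\geqslant3$, and
$H^2(L_{\emptyset,\omega})$ is finite. There are only finitely many $\omega$, and
Theorem 6.1(1) gives both statements.
\end{proof}

\begin{Theorem}
If $\dim_\Q\partial W\leqslant1$, then $\dim\partial W\leqslant2$. So a Coxeter group whose
boundary has dimension $n$ and rational dimension $1$ exists if and only if $n=1$ or $2$.
\end{Theorem}

\begin{proof}
The first statement follows from Theorem 6.1(2) and Theorem 6.2. Examples with $n=1$ and
$n=2$ are contained in the next theorem.
\end{proof}

\begin{Theorem}
If $\vcd_\Q W=2$, there is a finite set $P$ of primes such that
$$\vcd_{\F_p}W=\begin{cases}3&\text{if }p\in P,\\2&\text{if }p\notin P,\end{cases}\qquad
\vcd_\Z W=\begin{cases}3&\text{if }P\neq\emptyset,\\2&\text{if }P=\emptyset.\end{cases}$$
Every finite set of primes occurs for a right-angled Coxeter group.
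\end{Theorem}

\begin{proof}
Let $P$ be the set of primes $p$ such that $H_1(L_{\emptyset,S\setminus\tau})$ has
$p$-torsion for some $\tau\in L$. This set is finite. By Theorem 5.1, these complexes have
no integral homology in degrees $\geqslant2$. Since $\vcd_\Q W=2$, one of them has
positive first Betti number. The formulas now follow from Theorem 6.1(1) and the
universal coefficient theorem.

The realization is the known construction of \cite{BM},\cite{Dr1}. Given $P$, let $q$ be
the product of its elements, with $q=1$ if $P=\emptyset$. Attach a disc to a circle by a
map of degree $q$. Let $L$ be a flag triangulation of the resulting space with a vertex
whose link is a circle, and let $W$ be the right-angled Coxeter group with nerve $L$. If
the characteristic of a field $R$ is not in $P$, then $H_2(L;R)=0$. Since $\dim L=2$, the
same holds for all subcomplexes of $L$. So $L$ is $2$-Leray over $R$. It is not
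$1$-Leray, because some link is a circle. Hence $\vcd_RW=2$. For $p\in P$ we have
$H^2(L;\F_p)\neq0$, so $\vcd_{\F_p}W=3$.
\end{proof}

The last example shows the limits of Theorem 6.2.

\begin{Example}
Let $W$ be as in Theorem 6.4 with $P=\{p\}$. The nerve of $W\times W$ is the join $L*L$,
and the K\"unneth formula gives $\vcd_\Q(W\times W)=4$ and $\vcd_{\F_p}(W\times W)=6$. So
the inequality $\vcd_\Z\leqslant\vcd_\Q+1$ does not hold for all Coxeter groups. Our proof
rests on Theorem 4.1, whose analogue in the next degree fails by Example 4.4. We do not
know whether $\vcd_\Z W$ is bounded among Coxeter groups with $\vcd_\Q W=3$.
\end{Example}

\end{document}
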